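# Higher symmetries of multi-field Klein–Gordon systems: a converse to the integrability of Toda field theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all smooth potentials $V$, in any number of real fields, for which $u_{tx}=\nabla V(u)$ has a translation-invariant higher symmetry. No form is assumed for $V$, and the order of the symmetry is not bounded. An indecomposable system has such a symmetry exactly when it is a free field, the sine-Gordon equation, an affine Toda theory, or conformally invariant. Among indecomposable conformal systems, only the finite Toda theories can have polynomial integrals beyond those generated by the stress tensor. For one field the classification is the Zhiber–Shabat theorem of 1979.

## 1. Introduction

Let $E=\mathbb R^n$ with its Euclidean product, let $\Omega\subset E$ be open and convex, and let $V\in C^\infty(\Omega)$ be real. We study
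$$u_{tx}=\nabla V(u).\tag{1}$$

Write $u_j=\partial_x^ju$ and $v_j=\partial_t^ju$. A *symmetry* is a smooth $E$-valued function $G(u,u_1,\dots,u_k,v_1,\dots,v_k)$ such that $D_tD_xG=V''(u)G$ by virtue of (1). It need only be defined on $\Omega\times O\times O'$, with $O,O'\subset E^k$ open and convex. It is *higher* if it depends on some $u_j$ or $v_j$ with $j\ge2$.

Give $u_j$ weight $j$. A *polynomial symmetry* is a symmetry that is a weight-homogeneous polynomial in $u_1,u_2,\dots$ with constant real coefficients. A *polynomial integral* is a scalar polynomial $P(u_1,u_2,\dots)$ with $D_tP=0$.

### Previous results

For $n=1$, Zhiber and Shabat [14] proved that the nonlinear equations with higher symmetries are those of Liouville, sine- or sinh-Gordon, and Tzitzeica. For general $n$, the affine Toda theories are integrable [3, 4, 11]. The converse results I know of are partial.

- Shabat and Yamilov [13] (see also [10]) characterized Cartan matrices by the existence of a full set of integrals. They assume an exponential nonlinearity.
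- Hohler and Olaussen [6] asked which sums of real exponentials have higher conservation laws. They found the conformal family below. They also showed that a spin-3 current forces type $A_m$ or $A_m^{(1)}$.
- Gabai, Mazáč, Shieber, Vieira and Zhou [5] asked whether there are massive integrable theories (1) other than affine Toda theories. Using the absence of tree-level particle production, they treated two fields under a rank assumption on the cubic couplings. Dorey and Polvara [2] obtained constraints for any number of fields and left uniqueness open.
- Zhong and Zhou [15] recently derived the $A_N$ Toda potential on $\mathrm{AdS}_2$ from a spin-3 current, without assuming exponential form.

To my knowledge, no classification for arbitrary $V$ and arbitrary order was known for any $n\ge2$.

### New results

Call a subspace $F\subset E$ *invariant* if $V''(u)F\subset F$ for all $u$. Then $F^\perp$ is also invariant, and $V=V_F+V_{F^\perp}$, where $V_F$ depends only on the orthogonal projection $\pi_Fu$. A *block* is a minimal nonzero invariant subspace. The space $E$ is an orthogonal sum of blocks, and (1) decouples accordingly. We call $V$ *indecomposable* if $E$ is a block.

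Let $F$ be a block of dimension $r$. Ignoring additive constants in $V_F$, we call it:

- **free** if $r=1$ and $V_F$ is a polynomial of degree at most 2;
- **sine-Gordon** if $r=1$ and $V_F=c\cos(b\cdot u+\theta)$ with $c\neq0$ and $b\ne0$;
- **affine Toda** if $V_F=\sum_{i=0}^rc_ie^{\alpha_i\cdot u}$, where $c_i\ne0$, $\alpha_i\in F$, and $(2\alpha_i\cdot\alpha_j/\alpha_i\cdot\alpha_i)$ is a Cartan matrix of affine type, twisted or untwisted;
- **conformal** if $V_F$ is nonconstant and $V_F''\rho=\nabla V_F$ for some $\rho\in F$.

The last condition says that $V_F=e^{\rho\cdot u/|\rho|^2}W$ with $\partial_\rho W=0$. It covers the **finite Toda** potentials $\sum_{i=1}^rc_ie^{\alpha_i\cdot u}$, where $c_i\neq0$ and the Cartan matrix is of finite type.

**Theorem 1.** *The following are equivalent.*

1. *System (1) has a higher symmetry.*
2. *It has nonzero polynomial symmetries of arbitrarily large weight.*
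3. *Some block is free, sine-Gordon, affine Toda or conformal.*

*Moreover, if a block $F$ is of none of these types, then $\pi_FG=0$ for every polynomial symmetry $G$ of weight at least 2.*

**Theorem 2.** *Let $V$ be indecomposable and conformal, but not finite Toda. Put $T=\frac12u_1\cdot u_1-\rho\cdot u_2$. The polynomial integrals are exactly the polynomials in $T,D_xT,D_x^2T,\dots$. The polynomial symmetries of weight $s\ge2$ are exactly $Ru_1+(D_xR)\rho$, where $R$ is a real polynomial integral of weight $s-1$.*

**Corollary 3.** *Let $V$ be indecomposable with a nondegenerate critical point. Suppose (1) has a translation-invariant local conservation law whose characteristic, restricted to solutions, has order at least 2. Then $V$ is free, sine-Gordon or affine Toda.*

Indeed, the characteristic is a symmetry by Noether's theorem. A conformal potential has $V''\rho=0$ at every critical point, so it is excluded.

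As in [14], symmetries do not depend explicitly on $t$ or $x$. The proof uses positivity of the kinetic term. The results answer the uniqueness question of [2, 5] for integrability in the sense of local conservation laws. I do not prove that vanishing production amplitudes imply such a law.

### Method

Boyko, Lokaziuk and Popovych [1] classify the Lie symmetries of the scalar equations $u_{tx}=f(t,x,u)$. Their key idea is that each symmetry projects to a vector field on each characteristic line. There Lie's theorem leaves only subalgebras of $\mathfrak{sl}_2$ in the finite-dimensional case.

A similar projection appears for higher symmetries of systems. A higher symmetry $G$ forces $V$ to satisfy linear equations with constant coefficients, which define a set of complex *exponents* $\alpha$. We show that for each nonzero exponent
$$\alpha\cdot G=(D_x+\alpha\cdot u_1)R_\alpha .$$
This says that $G$ acts on $y=\int e^{\alpha\cdot u}dx$ as the generalized vector field $R_\alpha\partial_x$. So $G$ has one projection to the line for each exponent.

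We compare these projections using the generator $y^2\partial_y$ of Lie's $\mathfrak{sl}_2$. If they all agree, the system is conformal. Otherwise the exponents satisfy the Cartan integrality conditions.

Three ingredients are borrowed. The operator $S_\alpha$, by which $y^2\partial_y$ acts on jets, is the classical screening operator of [4]. Section 3 uses the characteristic Lie algebra of [10, 13]. Strings $\beta+k\alpha$ play a similar role in the work of Kozlov and Treshchev [9] on ordinary differential equations.

## 2. The classifying equation

Let $\mathcal A=\mathbb C[u_1,u_2,\dots]$ be the polynomial ring in the components of the $u_j$, $j\geq1$. Besides the weight, it carries the ordinary degree. We write $P^\top$ for the part of $P$ of highest degree. The dot product is extended bilinearly, and $\alpha^2=\alpha\cdot\alpha$.

With $u_0=u$, and for a function $U(u)$, put
$$D=\sum_{j\ge0}u_{j+1}\cdot\partial_{u_j},\qquad X_U=\sum_{j\ge1}D^{j-1}(\nabla U)\cdot\partial_{u_j}.$$
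On $\mathcal A$ we have $D_x=D$ and $D_t=X_V$, and $\ker D=\mathbb C$. A vector $G$ with entries in $\mathcal A$ is therefore a symmetry exactly when $U=V$ solves
$$DX_UG=U''G.\tag{2}$$
For fixed $G$, this is a linear system in $U$ with constant coefficients. In particular, all partial derivatives of $V$ solve it too.

Put $\delta P=\sum_{j\ge1}(-D)^{j-1}\partial_{u_j}P$. For $P$ of positive weight, $\delta P=0$ exactly when $P\in D\mathcal A$. We use Noether's theorem [12, §5.3] in the following form:

**(N)** *If $P\in\mathcal A$ is real and $X_VP=DQ$ for some $Q(u,u_1,\dots)$, then $\delta P$ is a symmetry.*

Indeed, on arbitrary functions $u(t,x)$, the expression $D_tP-D_xQ$ equals $\delta P\cdot(u_{tx}-\nabla V)$ modulo total $x$-derivatives. Thus $\delta P$ is the characteristic of a conservation law.

## 3. Reduction to polynomial symmetries

We first separate the two characteristic directions. Related reductions appear in [14] for $n=1$, and in [7] for conservation laws of a restricted class of systems.

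**Proposition 4.** *If (1) has a higher symmetry, then it has a nonzero polynomial symmetry of weight at least 2.*

*Proof.* Suppose first that there is a nonconstant polynomial integral $P$. We may take it real and homogeneous. By (N), $\delta(P^4)$ is a symmetry of weight at least 3. It is nonzero, since otherwise $\int P^4dx=0$ for all compactly supported $u_1(x)$.

Assume now that all polynomial integrals are constant.

*Claim. If $H$ is smooth and $D_tH$ is a polynomial in $u_1,u_2,\dots$ with coefficients depending only on $u$, then $H\in\mathcal A$.*

Put $v_0=u$. If $v_l$ were the last of the variables $v_0,v_1,\dots$ occurring in $H$, then $D_tH$ would depend on $v_{l+1}$. Hence $H=H(u_1,\dots,u_k)$ and $D_tH=X_VH$.

For $c\in\Omega$, regard $X_c=X_V|_{u=c}$ as a polynomial vector field on $E^k$. It lowers weight by one. These fields therefore generate a finite-dimensional nilpotent Lie algebra $\mathfrak n$, spanned by homogeneous fields of negative weight. The orbit of $0$ under the group $\exp\mathfrak n$ is the image of the polynomial map $Y\mapsto\exp(Y)\,0$.

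Suppose $\mathfrak n$ does not span the tangent space at $0$. Then this map has rank less than $nk$ everywhere, so a nonzero polynomial vanishes on the orbit. Choose one, $P$, whose highest weight is minimal. Each $X_cP$ vanishes on the orbit and has lower weight, so $X_cP=0$. Thus $P$ is a nonconstant integral, a contradiction.

Hence some homogeneous $Y_1,\dots,Y_{nk}\in\mathfrak n$ form a basis at $0$. Their determinant is homogeneous and nonzero at $0$, so it is a nonzero constant. All the $Y_iH$ are polynomials. It follows that all first derivatives of $H$ are polynomials, which proves the claim.

Let $G$ be a higher symmetry. After exchanging $t$ and $x$ if necessary, it depends on some $u_j$ with $j\ge2$. Put $G_j=\partial G/\partial u_j$. For $j\geq 1$ put
$$H_j=\partial(D_xG)/\partial u_j=D_xG_j+G_{j-1}.$$
Differentiating the symmetry equation in $u_j$, $j\ge1$, gives
$$D_tH_j=V''G_j-\sum_{i>j}H_i\,\frac{\partial(D^{i-1}\nabla V)}{\partial u_j}.$$
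Suppose $G_i$ has entries in $\mathcal A$ for all $i\ge j$. Then so does $H_i$ for $i>j$. By the claim so does $H_j$, and hence so does $G_{j-1}$. By descending induction, all $G_j$ with $j\ge0$ have entries in $\mathcal A$.

Equality of mixed derivatives shows that $G_0$ is constant. Therefore
$$G=G^+(u_1,u_2,\dots)+G_0u+G^-(v_1,v_2,\dots),$$
where $G^+$ is a polynomial without constant term. The last two summands contribute to the symmetry equation only terms free of $u_1,u_2,\dots$. So each homogeneous component of $G^+$ is a symmetry. Some nonzero component has weight at least 2. ∎

## 4. Exponents and projections to the line

If $G$ is a symmetry and $F$ is a block, then $\pi_FG$ is a symmetry. We therefore adopt the following hypothesis through Proposition 11.

**Standing hypothesis.** $F$ is a block, $\pi=\pi_F$, and $G\ne0$ is an $F$-valued polynomial symmetry of weight $s\ge2$. It may depend on all $n$ fields.

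By (2), the span of the coefficient vectors of $G$ is invariant, so it equals $F$. Thus
$$e\cdot G\ne0\qquad\text{for }0\ne e\in F_{\mathbb C}.\tag{3}$$

### The string lemma

Let $C$ be a commutative $\mathbb C$-algebra and let $\lambda\in C^n$. Define $C$-linear operators on $C\otimes\mathcal A$ by
$$D_\lambda=D+\lambda\cdot u_1,\qquad S_\lambda=\sum_{j\ge1}D_\lambda^{j-1}(1)\;\lambda\cdot\partial_{u_j}.$$
Formally $X_{e^{\lambda\cdot u}}=e^{\lambda\cdot u}S_\lambda$. The derivation $S_\lambda$ lowers weight by one. Checking on generators gives $S_\lambda D=D_\lambda S_\lambda$, and hence
$$S_\lambda D_\mu=D_{\lambda+\mu}S_\lambda+\lambda\cdot\mu.\tag{4}$$

By looking at terms of lowest degree, we see that $D_\lambda$ is injective in positive weight. It is also injective in weight zero if some coordinate of $\lambda$ is a unit. We will also use that a nonzero element of $\mathcal A$ is not a zero divisor in $C\otimes\mathcal A$.

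**Lemma 5.** *Let $\alpha\in E_{\mathbb C}$, $\mu\in C^n$ and $Q\in C\otimes\mathcal A$ satisfy $S_\alpha D_\mu Q=0$. Put $Q_k=S_\alpha^kQ$. Then for $k\ge1$,*
$$D_{\mu+k\alpha}Q_k=-c_kQ_{k-1},\qquad c_k=\tfrac k2\big(2\alpha\cdot\mu+(k-1)\alpha^2\big).\tag{5}$$
*If every $c_k$ is a unit, then $Q=0$.*

*Proof.* The case $k=1$ follows from (4). Applying $S_\alpha$ to (5) gives the next case, with $c_{k+1}=c_k+\alpha\cdot(\mu+k\alpha)$. Since $Q_k=0$ for large $k$, the last assertion follows by descending induction. ∎

### The exponents of V

Let $\lambda=(\lambda_1,\dots,\lambda_n)$ now be indeterminates, and put
$$J=\{q\in\mathbb C[\lambda]:q(\partial_u)V=0\},\qquad B=\mathbb C[\lambda]/J.$$
Each coefficient of $DX_VG-V''G$ has the form $q(\partial_u)V$, where $q$ is the corresponding coefficient of $D_\lambda S_\lambda G-(\lambda\cdot G)\lambda$. Hence
$$D_\lambda S_\lambda G=(\lambda\cdot G)\lambda\qquad\text{over }B.\tag{6}$$

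Let $Z\subset E_{\mathbb C}$ be the zero set of $J$. Its points are the *exponents*. This set may be infinite, and $B$ may have nilpotents.

For $\alpha\in Z$, let $B_\alpha$ be the local ring of $B$ at $\alpha$, and let $\hat\alpha\in B_\alpha^n$ be the image of $\lambda$. Identities involving $\hat\alpha$ and $\hat\beta$ are taken over $B_\alpha\otimes B_\beta$. Any hat may be dropped by reducing modulo the corresponding maximal ideal.

Let $E_\alpha\subset E_{\mathbb C}$ be the smallest subspace with $\hat\alpha\in B_\alpha\otimes E_\alpha$. It contains $\alpha$, and $\hat\alpha\cdot\hat\beta=0$ exactly when $E_\alpha\perp E_\beta$. Since $V$ is real, $\bar Z=Z$ and $E_{\bar\alpha}=\overline{E_\alpha}$.

A real subspace $F_1$ is invariant exactly when $(a\cdot\lambda)(b\cdot\lambda)=0$ in $B$ for all $a\in F_1$ and $b\perp F_1$. An element of $B$ vanishes if it vanishes in every $B_\alpha$. This gives:

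**(I)** *If each $E_\alpha$ is contained in $(F_1)_{\mathbb C}$ or is orthogonal to it, then $F_1$ is invariant.*

Put $\Delta=\{\alpha\in Z:\pi\alpha\ne0\}$. For $\alpha\in\Delta$, some $a\cdot\hat\alpha$ with $a\in F$ is a unit, so $E_\alpha\subset F_{\mathbb C}$. In the same way, $E_\alpha\perp F$ for nonzero $\alpha\in Z\setminus\Delta$.

**Lemma 6 (projection to the line).** *For each $\alpha\in\Delta$ there is a unique $R_\alpha\in\mathcal A$ of weight $s-1$ with*
$$\hat\alpha\cdot G=D_{\hat\alpha}R_\alpha.\tag{7}$$
*It is nonzero, and $S_{\hat\alpha}R_\alpha=0$. For $\alpha,\beta\in\Delta$,*
$$D_{\hat\alpha+\hat\beta}S_{\hat\alpha}R_\beta=(\hat\alpha\cdot\hat\beta)(R_\alpha-R_\beta).\tag{8}$$
*If $2\alpha\cdot\beta+m\alpha^2\ne0$ for all integers $m\ge0$, then $R_\alpha=R_\beta$.*

*Proof.* Choose $e\in B_\alpha^n$ with $e\cdot\hat\alpha=1$, and put $\hat R_\alpha=e\cdot S_{\hat\alpha}G\in B_\alpha\otimes\mathcal A$. By (6), $D_{\hat\alpha}\hat R_\alpha=\hat\alpha\cdot G$. By (6) again and injectivity, $S_{\hat\alpha}G=\hat R_\alpha\hat\alpha$.

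Apply $S_{\hat\alpha}$ to $\hat\beta\cdot G=D_{\hat\beta}\hat R_\beta$ and use (4). This gives (8) with $\hat R$ in place of $R$. The same computation within $B_\alpha$ gives $D_{2\hat\alpha}S_{\hat\alpha}\hat R_\alpha=0$, so $S_{\hat\alpha}\hat R_\alpha=0$.

Let $R_\alpha\in\mathcal A$ be the reduction of $\hat R_\alpha$. It is nonzero by (3). The identities just proved give
$$S_\alpha D_{\hat\beta}(\hat R_\beta-R_\alpha)=0.$$
Suppose $2\alpha\cdot\beta+m\alpha^2\ne0$ for all $m\ge0$. Then the constants in Lemma 5 are units of $B_\beta$, so $\hat R_\beta=R_\alpha$.

For $\beta\in\Delta$, put $\beta^*=\beta$ if $\beta^2\ne0$, and $\beta^*=\bar\beta$ if $\beta^2=0$. Since $\bar\beta\cdot\beta>0$, in both cases
$$2\beta^*\cdot\beta+m(\beta^*)^2\ne0\qquad(m\ge0).\tag{9}$$
Hence $\hat R_\beta=R_{\beta^*}$ lies in $\mathcal A$, and so $\hat R_\beta=R_\beta=R_{\beta^*}$. Uniqueness follows from injectivity. ∎

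For example, the symmetry $G=u_3-\frac12u_1^3$ of $u_{tx}=\sinh u$ has the two projections $R_{\pm1}=\pm u_2-\frac12u_1^2$.

## 5. Comparing two projections

For $\alpha^2\ne0$, let $\sigma_\alpha$ be the reflection $e\mapsto e-2(\alpha\cdot e)\alpha/\alpha^2$. It acts on $\mathcal A$ by $e\cdot u_j\mapsto(\sigma_\alpha e)\cdot u_j$.

**Lemma 7.** *If $\alpha^2\ne0$, $P\in\mathcal A$ and $S_\alpha P=0$, then $P^\top$ is $\sigma_\alpha$-invariant.*

*Proof.* Put $a=\alpha\cdot u_1$, and let $w=Da-\frac12a^2$ be the Miura variable. Let $b_1,\dots,b_{n-1}$ be a basis of $\alpha^\perp$. The elements $a$, $D^jw$ ($j\ge0$) and $b_i\cdot u_j$ ($j\ge1$) freely generate $\mathcal A$.

The derivation $S_\alpha$ sends $a$ to $\alpha^2$ and kills the other generators. So $P$ is a polynomial in the $D^jw$ and $b_i\cdot u_j$. Their top parts, $-\frac12D^j(a^2)$ and $b_i\cdot u_j$, are algebraically independent. Hence $P^\top$ is a polynomial in these top parts, all of which are invariant. ∎

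**Lemma 8.** *Let $\alpha,\beta\in\Delta$ with $R_\alpha\ne R_\beta$.*

*(a) If $\alpha\cdot\beta=0$, then $E_\alpha\perp E_\beta$.*

*(b) If $\alpha\cdot\beta\ne0$, then $\alpha^2$ and $\beta^2$ are nonzero, and*
$$m=-2\alpha\cdot\beta/\alpha^2,\qquad m'=-2\alpha\cdot\beta/\beta^2$$
*are positive integers. Moreover $B_\beta=\mathbb C$, and no other $\gamma\in\Delta$ has $R_\gamma=R_\beta$.*

*(c) In case (b), $mm'\le4$.*

*Proof.* (a) First, $\alpha+\beta\ne0$. Otherwise $\bar\alpha^2=0$ while $\bar\alpha\cdot\alpha$ and $\bar\alpha\cdot\beta$ are nonzero, and Lemma 6 would give $R_\alpha=R_{\bar\alpha}=R_\beta$.

Now use (8) repeatedly. Without hats it gives $S_\alpha R_\beta=0$. With a hat on $\beta$ only, it then gives $\alpha\cdot\hat\beta=0$. By symmetry $\hat\alpha\cdot\beta=0$. With a hat on $\alpha$ only, it now gives $S_{\hat\alpha}R_\beta=0$. With both hats it finally gives $\hat\alpha\cdot\hat\beta=0$.

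(b) The first assertion follows from the last sentence of Lemma 6. Put $Q=R_\beta-R_\alpha$ and $Q_k=S_\alpha^kQ$, and let $Q_l$ be the last nonzero term.

Take any $\gamma\in\Delta$ with $R_\gamma=R_\beta$, allowing $\gamma=\beta$. Then $S_\alpha D_{\hat\gamma}Q=0$, so (5) holds with $\mu=\hat\gamma$. The case $k=l+1$ gives $2\alpha\cdot\hat\gamma=-l\alpha^2$. Consequently $l=m$ and $\alpha\cdot\hat\gamma=\alpha\cdot\beta$.

Subtracting the cases $k=1$ for $\mu=\hat\gamma$ and for $\mu=\beta$ gives
$$\big((\hat\gamma-\beta)\cdot u_1\big)Q_1=0.$$
Since $m\ge1$, we have $Q_1\ne0$. Thus $\hat\gamma=\beta$, which means that $\gamma=\beta$ and $B_\beta=\mathbb C$.

(c) If $\alpha$ and $\beta$ are proportional, then $mm'=4$. Assume they are independent. With $\mu=\beta$, the constants $c_1,\dots,c_m$ are nonzero. Taking top parts in (5) gives
$$(\beta\cdot u_1)\,Q^\top=\mathrm{const}\cdot Q_m^\top\prod_{k=0}^m\big((\beta+k\alpha)\cdot u_1\big).$$
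The reflection $\sigma_\alpha$ permutes the factors of the product. It fixes $Q_m^\top$ by Lemma 7. Hence the nonzero polynomial
$$\Phi=(\alpha\cdot u_1)(\beta\cdot u_1)\,Q^\top$$
changes sign under $\sigma_\alpha$. By symmetry it changes sign under $\sigma_\beta$.

Put $g=\sigma_\alpha\sigma_\beta$. Then $\Phi$ is divisible by $(g^k\alpha)\cdot u_1$ for every $k$, so the line $\mathbb C\alpha$ has a finite $g$-orbit. We have
$$g\alpha=(mm'-1)\alpha+m'\beta,\qquad g\beta=-m\alpha-\beta.$$
On this plane $g$ has determinant 1 and trace $mm'-2$. If $mm'>4$, its eigenvalues have different moduli, so only its eigenlines have finite orbits. But $\mathbb C\alpha$ is not an eigenline. ∎

## 6. The zero exponent

The next lemma excludes polynomial terms coupled to nonzero exponents.

**Lemma 9.** *Suppose $\Delta\ne\emptyset$. Then $\sum_{\alpha\in\Delta}E_\alpha=F_{\mathbb C}$, and $E_\gamma\perp F$ for all $\gamma\in Z\setminus\Delta$. Consequently, if $q\in\mathbb C[\lambda]$ vanishes in $B_\alpha$ for all $\alpha\in\Delta$, then $q(\partial_u)\nabla V_F=0$.*

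*Proof.* The subspace $L=\sum_{\alpha\in\Delta}E_\alpha\subset F_{\mathbb C}$ is stable under conjugation, so it has an orthogonal projection $\pi_L$. By (I) and the minimality of $F$, it suffices to prove $E_0\perp L$ when $0\in Z$. The last assertion then follows because $q\,\pi\lambda$ vanishes in every local ring of $B$.

Write $\nu=\hat0$. Let $\mathfrak m$ be the maximal ideal of $B_0$, and let $\mathfrak a$ be the ideal generated by the coordinates of $\pi_L\nu$. We work over the local ring $C=B_0/\mathfrak m\mathfrak a$.

There (6) gives $D_\nu S_\nu\pi_LG=(\nu\cdot G)\pi_L\nu=0$. Since $s-1>0$, it follows that $S_\nu\pi_LG=0$. For $\beta\in\Delta$, applying $S_\nu$ to (7) therefore gives
$$D_{\nu+\hat\beta}S_\nu R_\beta=-(\nu\cdot\hat\beta)R_\beta.\tag{10}$$

Drop the hat and apply $S_{\beta^*}$, which kills $R_\beta=R_{\beta^*}$. We obtain $S_{\beta^*}D_{\nu+\beta}(S_\nu R_\beta)=0$. By (9) and Lemma 5, $S_\nu R_\beta=0$.

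Now (10) gives $\nu\cdot\hat\beta=0$ for all $\beta\in\Delta$. So $\pi_L\nu=0$ over $C$, that is, $\mathfrak a=\mathfrak m\mathfrak a$. By Nakayama's lemma $\mathfrak a=0$, which says that $E_0\perp L$. ∎

**Lemma 10.** *If $\Delta=\emptyset$, then $F$ is free.*

*Proof.* The coordinates of $\pi\lambda$ vanish on $Z$, so they are nilpotent in $B$ by the Nullstellensatz. Thus $V_F$ is a polynomial. If its degree is at most 2, its Hessian is a constant symmetric matrix, and minimality gives $\dim F=1$.

Suppose its degree is at least 3. Differentiating $V$ along $F$ if necessary, we get a solution $U$ of (2) whose $F$-summand has degree exactly 3. Let $e$ maximize $U'''(e,e,e)$ on the unit sphere of $F$. Then $K=\partial_eU$ is a quadratic polynomial, with $\nabla K=Mu+b$. Here $M$ is symmetric, $\operatorname{im}M\subset F$, and $Me=\kappa e$ with $\kappa>0$. Equation (2) for $K$ reads
$$DX_KG=MG.\tag{11}$$

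Choose an orthonormal eigenbasis of $M$, with eigenvalues $\kappa_i$. Call a variable $u^i_j$ *massive* if $\kappa_i\ne0$. Suppose a massive variable $u^i_j$ occurs in $G$, with $j$ as small as possible.

The coefficient of $u^i_{j-1}$ on the left of (11) is $\kappa_iD(\partial G/\partial u^i_j)$, and this variable is absent on the right. So $\partial G/\partial u^i_j$ is a nonzero constant, which forces $j=s$. Hence
$$G=Au_s+N,$$
where $A$ is a constant matrix, $N$ contains no massive variables, and all terms of $N$ have degree at least 2.

Put $a=A^{\mathsf T}e$ and $h=e\cdot N$. The $e$-component of (11) is
$$Ma\cdot u_s+D(b\cdot\partial_{u_1}h)=\kappa\,a\cdot u_s+\kappa h.$$
Comparing highest degrees gives $h=0$, and then $Ma=\kappa a$. Thus $e\cdot G=a\cdot u_s$, and $a\ne0$ by (3).

The $e$-component of (2) for $U$ is now
$$D^s(\partial_aU)=(Mu+b)\cdot G.$$
Restrict $u_1,\dots,u_s$ to $\operatorname{im}M$. Then $N=0$, so the right side does not involve $u_1,\dots,u_{s-1}$. The left side is
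$$\nabla(\partial_aU)\cdot u_s+\tfrac12\sum_{j=1}^{s-1}\tbinom sj\,U'''(a,u_j,u_{s-j}).$$
Hence the symmetric form $U'''(a,\cdot,\cdot)$ vanishes on $\operatorname{im}M$. This is impossible, because $a,e\in\operatorname{im}M$ and $U'''(a,a,e)=\kappa|a|^2\ne0$. ∎

## 7. Proof of Theorem 1

**Proposition 11.** *Under the standing hypothesis, at least one of the following holds.*

*(i) $F$ is free, sine-Gordon, finite Toda or affine Toda.*

*(ii) $F$ is conformal with vector $\rho$, and $G=R\,\pi u_1+(DR)\rho$ for a real $R\in\mathcal A$. If $F=E$, then $R$ is an integral.*

*Proof.* By Lemma 10 we may assume $\Delta\ne\emptyset$.

**Case 1: all $R_\alpha$ equal one polynomial $R$.** It is real, because $\overline{R_\alpha}=R_{\bar\alpha}$. By (7),
$$\hat\alpha\cdot(G-R\,\pi u_1)=DR\ne0\qquad(\alpha\in\Delta).$$
Comparing the coefficients of a monomial that occurs in $DR$, we find $\rho\in F$ with $\hat\alpha\cdot\rho=1$ for all $\alpha\in\Delta$. Lemma 9 gives $V_F''\rho=\nabla V_F$. Also $V_F$ is nonconstant, since $\Delta\neq\emptyset$.

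The $F$-valued polynomial $G-R\,\pi u_1-(DR)\rho$ is orthogonal to every $E_\alpha$ with $\alpha\in\Delta$, so it is zero. If $F=E$, then $S_\lambda R$ vanishes in every local ring of $B$, by Lemmas 6 and 9. Hence $X_VR=0$.

**Case 2: the $R_\alpha$ are not all equal.** The set $\Delta$ cannot be split into two nonempty parts such that $E_\alpha\perp E_\beta$ whenever $\alpha$ and $\beta$ lie in different parts. Indeed, each part would be stable under conjugation, since $\alpha\cdot\bar\alpha>0$. By (I) and Lemma 9, the sum of the $E_\alpha$ over one part would then give a proper nonzero invariant subspace of $F$.

Group the elements of $\Delta$ into classes with equal $R_\alpha$. By the previous paragraph and Lemma 8(a), each class contains some $\beta$ with $\alpha\cdot\beta\ne0$ for an $\alpha$ outside that class. By Lemma 8(b), the class is $\{\beta\}$, with $B_\beta=\mathbb C$ and $\beta^2\ne0$.

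So Lemma 8 applies to every pair of distinct elements of $\Delta$. The numbers
$$a_{\alpha\beta}=2\alpha\cdot\beta/\alpha^2\qquad(\alpha\ne\beta)$$
are nonpositive integers. The graph that joins nonorthogonal elements of $\Delta$ is connected.

Suppose some $\alpha=a+ib\in\Delta$, with $a,b$ real, has $b\ne0$. Apply Lemma 8 to $\alpha$ and $\bar\alpha$. Since $\alpha\cdot\bar\alpha>0$, part (b) shows that $\alpha^2$ is real and negative, so $\alpha^2=|a|^2-|b|^2$. Part (c) gives
$$|a|^2+|b|^2\le|b|^2-|a|^2.$$
Thus $a=0$ and $-\alpha\in\Delta$. For any third $\gamma\in\Delta$, both $a_{\alpha\gamma}$ and $a_{-\alpha,\gamma}=-a_{\alpha\gamma}$ are nonpositive, so $\gamma\perp\alpha$. By connectedness $\Delta=\{\pm ib\}$, and $\dim F=1$.

Otherwise $\Delta$ consists of real nonzero vectors with pairwise nonacute angles. It is therefore finite, and it spans $F$ by Lemma 9. The matrix $(2\alpha\cdot\beta/\alpha^2)$ is an indecomposable generalized Cartan matrix with a positive semidefinite symmetrization. Such a matrix is of finite or affine type [8, Ch. 4]. Its rank is $\dim F$.

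In both situations $\Delta$ is finite and each $B_\alpha$, $\alpha\in\Delta$, equals $\mathbb C$. Choose polynomials $q_\alpha$ equal to 1 at $\alpha$ and to 0 on the rest of $\Delta$. By Lemma 9,
$$\nabla V_F=\sum_{\alpha\in\Delta}q_\alpha(\partial_u)\nabla V_F,$$
and the $\alpha$-th term is a gradient killed by $\partial_u-\alpha$. It therefore equals $c_\alpha\alpha e^{\alpha\cdot u}$. We have $c_\alpha\ne0$, because $q_\alpha\pi\lambda$ does not vanish at $\alpha\in Z$. So $V_F=\sum c_\alpha e^{\alpha\cdot u}$ up to a constant, and (i) holds. ∎

*Proof of Theorem 1.* Proposition 11, applied to $\pi_FG$, gives the last assertion. Together with Proposition 4, it shows that each of statements 1 and 2 implies statement 3.

For the converse we may assume $F=E$, since a symmetry of one block is a symmetry of the whole system. A free field has the symmetries $u_s$ for all $s$.

In the conformal case, $D_tT=u_1\cdot(\nabla V-V''\rho)=0$. For any polynomial integral $R$,
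$$D_xD_t\big(Ru_1+(DR)\rho\big)=D(R\nabla V)=V''\big(Ru_1+(DR)\rho\big).\tag{12}$$
Taking $R=T^m$ gives higher symmetries of weight $2m+1$.

For affine Toda theories we use the known existence theorem [3, 4]. For every affine Cartan matrix there are homogeneous $P\in\mathcal A\setminus D\mathcal A$ of arbitrarily large weight such that $X_{e^{\alpha_i\cdot u}}P$ is a total $x$-derivative for every $i$. Replacing $u$ by $iu$ in type $A_1^{(1)}$ covers sine-Gordon. Taking real or imaginary parts and using (N), we get nonzero polynomial symmetries of arbitrarily large weight.

These symmetries are higher once their weight exceeds 1. Indeed, if $G=G(u_1)$, the coefficient of $u_2$ in (2) gives $(\nabla V\cdot\partial_{u_1})\,\partial G/\partial u_1=0$. The values of $\nabla V$ span $E$, so $G$ would be linear. ∎

## 8. Proof of Theorem 2

A conformal potential in one field is of finite Toda type $A_1$, so $n\ge2$ and $V$ is neither free nor sine-Gordon. It is not affine Toda either: conformality would require $\rho\cdot\alpha_i=1$ for all $i$, whereas a positive combination of the $\alpha_i$ vanishes. The vector $\rho$ is unique, because the common kernel of the $V''(u)$ is a proper invariant subspace.

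By Proposition 11 and (12), the polynomial symmetries of weight at least 2 are exactly $Ru_1+(DR)\rho$ with $R$ an integral. In particular, each has top part $R^\top u_1$. It remains to determine the integrals.

Let $P$ be a real homogeneous nonconstant integral. Put $\tau=T^\top=\frac12u_1\cdot u_1$. By (N), $\delta(PT^m)$ is a symmetry of weight at least 2 for each $m\ge1$. The polynomial $\delta(P^\top\tau^m)$ is either zero or the top part of this symmetry. So it is a scalar multiple of $u_1$.

It follows that, for every skew-symmetric matrix $\omega$, the linear differential operator
$$\phi\longmapsto\omega u_1\cdot\sum_j(-D)^{j-1}\big(\phi\,\partial_{u_j}P^\top\big)$$
kills all the $\tau^m$. These are linearly independent over the constants, and a nonzero ordinary differential operator has finite-dimensional kernel. So the operator is zero, and so is its adjoint:
$$\sum_jD^{j-1}(\psi\,\omega u_1)\cdot\partial_{u_j}P^\top=0\qquad\text{for all }\psi.$$

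Thus the value of $P^\top$ on a curve $u_1=p(x)$ is unchanged when $p(x)$ is replaced by $g(x)p(x)$, for any smooth $g$ with values in $SO(n)$. Near a point where $p\ne0$, we can rotate $p$ to either of $\pm|p|e_1$, since $n\ge2$. Hence $P^\top$ is an even polynomial in $r=\sqrt{2\tau}$ and its derivatives.

Each $(D^jr)/r$ is a polynomial in $\tau^{-1},D\tau,D^2\tau,\dots$. Therefore
$$\tau^lP^\top=\Theta(\tau,D\tau,D^2\tau,\dots)$$
for some polynomial $\Theta$ and some $l\ge0$. Take $l$ minimal.

Suppose $l>0$. Evaluate this identity at complex jets with $u_1\ne0$ and $u_1\cdot u_1=0$. There the quantities $D^j\tau=u_1\cdot u_{j+1}+\cdots$, $j\ge1$, take arbitrary values. So $\Theta$ is divisible by its first argument, contradicting minimality.

Hence $P^\top=\Theta(\tau,D\tau,\dots)$. The $D^j\tau$ are algebraically independent, so $\Theta$ is homogeneous in both degree and weight. Then $P-\Theta(T,DT,\dots)$ is a homogeneous integral of lower degree than $P$. Induction on the degree completes the proof. ∎
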